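\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\title[Non-superrigid complex hyperbolic lattices]{Infinitely many commensurability classes of non-superrigid complex hyperbolic lattices}
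\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that $\PU(3,1)$ contains infinitely many commensurability
classes of cocompact lattices that are not superrigid. Every arithmetic
lattice in $\PU(3,1)$ defined by a Hermitian form over $\Q(\zeta_5)$ has
a subgroup of finite index that maps onto a discrete Zariski-dense
subgroup of $\PU(4,1)$. We also give a negative answer to a question of
Stover on virtual retractions of ball quotients.
\end{abstract}
\maketitle

\section{Introduction}

A lattice $\Lambda$ in a simple Lie group $G$ is \emph{superrigid} if
every homomorphism from $\Lambda$ to a connected adjoint simple group
over a local field of characteristic zero, with unbounded Zariski-dense
image, extends continuously to $G$. Margulis \cite{Margulis91} proved
superrigidity in real rank at least two and showed that it implies
arithmeticity. Corlette \cite{Corlette92} and Gromov--Schoen \cite{GS92}
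proved it for the quaternionic hyperbolic spaces of dimension at least
two and for the Cayley plane. For real hyperbolic space it fails in
infinitely many commensurability classes in each dimension, as the
nonarithmetic lattices of \cite{GPS87} show.

Much less is known for $\PU(n,1)$, $n\ge2$. The nonarithmetic lattices
in the literature form twenty-three commensurability classes in
$\PU(2,1)$ \cite{Mostow80,DM86,DPP,Yu} and two in $\PU(3,1)$
\cite{DM86,DerauxLattice}. Fisher \cite[Question~3.5]{FisherICM} asks
for which $n$ there are infinitely many. A positive answer for some $n$
would require a positive answer to the following weaker question: does
superrigidity fail for infinitely many commensurability classes of
lattices in $\PU(n,1)$? For the general problem of determining the
extent of superrigidity in these groups, see
\cite[\S3.2]{FisherSurvey} and \cite[\S1]{BMSU}.

Apart from Galois conjugation, the known sources of nonextendable
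representations are mostly holomorphic maps between particular ball
quotients. Mostow \cite[\S22]{Mostow80} found a surjection with infinite
kernel between two lattices in $\PU(2,1)$, and Livn\'e \cite{Livne}
found ball quotient surfaces fibered over hyperbolic curves. Toledo
\cite{Toledo} and Deraux \cite{DerauxForget} studied such maps among the
Deligne--Mostow quotients. Deroin and March\'e \cite{DeroinMarche}
obtained further examples from the Fibonacci representations of mapping
class groups. Each of these constructions involves finitely many
commensurability classes, and we know of no earlier infinite family for
any $n\ge2$. We answer the weaker question for $n=3$.

Put
\[
 \zeta=e^{2\pi i/5},\qquad K=\Q(\zeta),\qquad \OO=\Z[\zeta],\qquad
 F=\Q(\sqrt5).
\]
Call a Hermitian space $V$ of dimension $n+1$ over $K$
\emph{admissible} if it has signature $(n,1)$ at the given embedding of
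$K$ and is positive definite at the embedding $\zeta\mapsto\zeta^2$.
Let $\Gamma(V)\subset\PU(n,1)$ be the projective image of the unitary
group of an $\OO$-lattice in $V$. It is a cocompact arithmetic lattice
\cite{BHC}, and up to commensurability it depends only on $V$. For a
prime $p$, let $V_p$ be the admissible space $K^4$ with the form
\[
 |z_1|^2+|z_2|^2+|z_3|^2-\frac{1+\sqrt5}{2}\,p\,|z_4|^2 .
\]

\begin{thm}\label{thm:main}
Let $V$ be an admissible space of dimension four. For every $k\ge1$
there are a finite-index subgroup $\Lambda\subset\Gamma(V)$ and a
homomorphism
\[
 \Lambda\longrightarrow\PU(4,1)^k
\]
with discrete Zariski-dense image. The lattice $\Lambda$ is not
superrigid. Moreover, the lattices $\Gamma(V_p)$ with
$p\equiv\pm2\pmod5$ are pairwise incommensurable, even after
conjugation. Hence $\PU(3,1)$ contains infinitely many commensurability
classes of cocompact lattices that are not superrigid.
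\end{thm}

The lattices are realized as stabilizers of hyperplanes in a single
four-ball. Mostow's lattice $\Gamma\subset\PU(4,1)$ with weights
$(3,3,3,3,3,3,2)/10$ is a quotient of the braid group on six strands.
The five-dimensional representation of Jones \cite[\S10]{Jones} descends
to a second homomorphism $\rho\colon\Gamma\to\PU(4,1)$. We show that
$\Gamma$ contains three complex reflections whose images under $\rho$
already generate a Zariski-dense group. Three reflections in dimension
five fix a plane pointwise. This plane is totally positive definite, so
it contains a vector of any prescribed totally positive norm. The
orthogonal complements of these vectors exhaust the admissible spaces of
dimension four, and each of their stabilizers contains the three
reflections.

The closest earlier work is \cite{DeroinMarche}. Deroin and March\'e
show that the Fibonacci representation in genus two with one marked
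point uniformizes a four-dimensional ball quotient, and that the one
without a marked point also takes values in $\PU(4,1)$. Thus a
homomorphism of the same kind as $\rho$ is implicit in their paper,
through the map forgetting the point. We construct $\rho$ directly.
Bader--Fisher--Miller--Stover \cite{BFMS} and
Baldi--Miller--Stover--Ullmo \cite{BMSU} proved, under hypotheses on the
target or on the representation, that nonextendable representations stay
Zariski dense on most geodesic subgroups. The argument with three
reflections is elementary and does not use their results.

Restriction passes representations from a lattice to a geodesic
subgroup, and a retraction would pass them back. Stover
\cite[Question~5]{Stover} asks whether a quotient of $\B^n$ containing a
totally geodesic quotient of $\B^m$ always has a finite cover that
retracts onto one of its $m$-dimensional geodesic suborbifolds. A short
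argument at a cusp shows that the answer is no.

\begin{thm}\label{thm:retract}
Let $X$ be a Picard modular variety of dimension $n\ge3$. Then $X$
contains totally geodesic divisors of finite volume, and no finite cover
of $X$ retracts onto such a divisor.
\end{thm}

Section~\ref{sec:lattice} describes $\Gamma$, and
Section~\ref{sec:jones} constructs $\rho$ and the three reflections.
Section~\ref{sec:mirrors} restricts $\rho$ to hyperplane stabilizers.
Section~\ref{sec:comparison} separates the commensurability classes and
completes the proof of Theorem~\ref{thm:main}.
Theorem~\ref{thm:retract} is proved in Section~\ref{sec:retract}.

Hermitian forms are linear in the first variable, and the ball is the
set of negative lines. A subgroup of $\PU(4,1)$ is Zariski dense exactly
when it is Zariski dense in $\PGL_5(\C)$.

\section{The four-dimensional lattice}\label{sec:lattice}

Let $V_0=K^5$, with basis $r_1,\ldots,r_5$ and Hermitian form
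\[
 h(r_j,r_j)=1,\qquad h(r_{j+1},r_j)=\frac1{\zeta-1},\qquad
 h(r_j,r_l)=0\quad(|j-l|\ge2).
\]
The Gram matrix is tridiagonal, with eigenvalues
\[
 1-\frac{2\cos(j\pi/6)}{|\zeta-1|},\qquad 1\le j\le5 .
\]
Since $1<|\zeta-1|<\sqrt3<|\zeta^2-1|$, the space $V_0$ is admissible.
The complex reflections
\[
 R_j(x)=x+(\zeta-1)h(x,r_j)r_j
\]
have order five. They satisfy
\[
 R_jr_j=\zeta r_j,\qquad R_jr_{j+1}=r_{j+1}+r_j,\qquad
 R_jr_{j-1}=r_{j-1}-\zeta r_j,
\]
and fix the other basis vectors. In particular they preserve $\OO^5$.

Write $\sigma_1,\ldots,\sigma_5$ for the standard generators of the
braid group $\Br_6$. The assignment $\sigma_j\mapsto R_j$ is the reduced
Burau representation with parameter $-\zeta$. Let
$\Gamma\subset\PU(4,1)$ be its projective image. The full twists
\[
 z_5=(\sigma_1\sigma_2\sigma_3\sigma_4)^5,\qquad
 z_6=(\sigma_1\sigma_2\sigma_3\sigma_4\sigma_5)^6
\]
are central in $\Br_5$ and $\Br_6$, respectively.

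Let $\mathcal M$ be the orbifold of six unordered distinct points of
$\C$ modulo affine transformations. Its fundamental group is
$\Br_6/\langle z_6\rangle$. Give each of the six points the weight
$3/10$, and give $\infty$ the weight $2/10$. Up to complex conjugation,
the projective hypergeometric monodromy for these weights is the
representation above; see \cite{DM86,McMullen}. The weights satisfy
Mostow's half-integrality condition, because
\[
 \Bigl(1-\frac3{10}-\frac3{10}\Bigr)^{-1}=\frac52,\qquad
 \Bigl(1-\frac3{10}-\frac2{10}\Bigr)^{-1}=2 .
\]
No subset of the weights has sum one. We use Mostow's theorem
\cite{Mostow86} in the following form; see also
\cite[Theorem~0.2]{Thurston}.

\begin{thm}[Mostow]\label{thm:mostow}
The group $\Gamma$ is a cocompact lattice. The period map identifies
$\Gamma\backslash\B^4$ with the space of stable configurations for these
weights, modulo permutations of the six points. It identifies
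$\mathcal M$ with an open suborbifold, compatibly with the monodromy
$\pi_1(\mathcal M)\to\Gamma$.
\end{thm}

It follows that $\Gamma$ has finite index in $\Gamma(V_0)$, when the
latter is defined by $\OO^5$.

\begin{lem}\label{lem:kernel}
The kernel of $\Br_6\to\Gamma$ is contained in the normal closure of
$\sigma_1^5$, $z_5$ and $z_6$.
\end{lem}

\begin{proof}
The complement of $\mathcal M$ consists of two irreducible divisors.
Along the first, two of the six points coincide, and a meridian is
$\sigma_1$. Along the second, one of the six points equals $\infty$.
A meridian moves this point once around the other five, so it is
$z_6z_5^{-1}$ up to orientation.

Let $\B^\circ\subset\B^4$ be the inverse image of $\mathcal M$. The
kernel of $\pi_1(\mathcal M)\to\Gamma$ is $\pi_1(\B^\circ)$. The ball is
simply connected and $\B^4\setminus\B^\circ$ is an analytic
hypersurface. Hence $\pi_1(\B^\circ)$ is generated by meridians of its
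components. Each of these is conjugate in $\pi_1(\mathcal M)$ to a power
of $\sigma_1$ or of $z_6z_5^{-1}$. Since $R_1$ has projective order
five, the exponent in the first case is divisible by five.
\end{proof}

\section{The Jones representation}\label{sec:jones}

Put
\[
 \delta=|\zeta-1|,\qquad c=\frac{\zeta-1}{\delta}.
\]
Then $\delta^2=(5-\sqrt5)/2$, $1+c\delta=\zeta$ and $c^2=-\zeta$.
Take as a basis of $\C^5$ the noncrossing matchings of six points,
\begin{gather*}
 m_1=(12)(34)(56),\qquad m_2=(16)(23)(45),\\
 m_3=(12)(36)(45),\qquad m_4=(14)(23)(56),\qquad m_5=(16)(25)(34).
\end{gather*}
The Temperley--Lieb generators with loop value $\delta$ act as in
Table~\ref{tab:TL}.
\begin{table}[htbp]
\centering
\begin{tabular}{cccccc}
\toprule
 &$m_1$&$m_2$&$m_3$&$m_4$&$m_5$\\
\midrule
$e_1$&$\delta m_1$&$m_3$&$\delta m_3$&$m_1$&$m_1$\\
$e_2$&$m_4$&$\delta m_2$&$m_2$&$\delta m_4$&$m_2$\\
$e_3$&$\delta m_1$&$m_5$&$m_1$&$m_1$&$\delta m_5$\\
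$e_4$&$m_3$&$\delta m_2$&$\delta m_3$&$m_2$&$m_2$\\
$e_5$&$\delta m_1$&$m_4$&$m_1$&$\delta m_4$&$m_1$\\
\bottomrule
\end{tabular}
\caption{The vectors $e_jm_l$.}
\label{tab:TL}
\end{table}
They satisfy $e_j^2=\delta e_j$ and $e_je_{j\pm1}e_j=e_j$, and $e_j$
commutes with $e_l$ for $|j-l|\ge2$. Define
\[
 J(\sigma_j)=I+ce_j .
\]
The two sides of the braid relation for $\sigma_j,\sigma_{j+1}$ differ
by $c(1+c\delta+c^2)(e_j-e_{j+1})=0$. Thus $J$ is a representation of
$\Br_6$. Each $e_j/\delta$ is an idempotent of rank two, so
$J(\sigma_j)$ has order five and eigenvalues $1,1,1,\zeta,\zeta$.

\subsection{The invariant form}

The $e_j$ are self-adjoint for the Hermitian form $g$ with Gram matrix
\[
 \begin{pmatrix}
 \delta^2&1&\delta&\delta&\delta\\
 1&\delta^2&\delta&\delta&\delta\\
 \delta&\delta&\delta^2&1&1\\
 \delta&\delta&1&\delta^2&1\\
 \delta&\delta&1&1&\delta^2
 \end{pmatrix}.
\]
This is the usual form counting loops, divided by $\delta$. Hence $J$
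preserves $g$. The Gram matrix acts by $\delta^2-1$ on $m_1-m_2$,
$m_3-m_4$ and $m_4-m_5$. On the span of $m_1+m_2$ and $m_3+m_4+m_5$ it
has positive trace and determinant
\[
 (\delta^2+1)(\delta^2+2)-6\delta^2=(\delta^2-1)(\delta^2-2).
\]
Since $1<\delta^2<2$, the signature of $g$ is $(4,1)$.

Let $V_1$ be the $K$-span of
\[
 m_1,\quad m_2,\quad cm_3,\quad cm_4,\quad cm_5 .
\]
In this basis the entries of $J(\sigma_j)$ belong to $\{0,1,\pm\zeta\}$,
and those of $g$ belong to $\{1,\delta^2,\zeta^{\pm1}-1\}$. Applying
$\zeta\mapsto\zeta^2$ gives the same construction with $\delta^2$
replaced by $(5+\sqrt5)/2>2$, and then the form is positive definite.
Thus $V_1$ is admissible, and the projective image of $J$ lies in the
lattice $\Gamma(V_1)$ defined by this basis.

\begin{prop}\label{prop:rho}
The restriction of $J$ to $\Br_5$ is irreducible, and $J$ induces a
homomorphism
\[
 \rho\colon\Gamma\longrightarrow\Gamma(V_1)\subset\PU(4,1).
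\]
\end{prop}

\begin{proof}
Let $A$ be the unital $\C$-algebra generated by $e_1,\ldots,e_4$. It is
spanned by $J(\Br_5)$ and is closed under adjoints.
Table~\ref{tab:TL} gives
\[
 e_4m_1=m_3,\qquad e_2m_1=m_4,\qquad e_2m_3=m_2,\qquad e_3m_2=m_5,
\]
so $Am_1=\C^5$. It also gives $e_1e_3x=g(x,m_1)m_1$ for every $x$.
If $x\ne0$, choose $u\in A$ with $g(x,um_1)\ne0$. Then $e_1e_3u^*x$ is a
nonzero multiple of $m_1$, and $Ax=\C^5$. This proves irreducibility.

By Schur's lemma, $J(z_5)$ and $J(z_6)$ are scalar. Also
$J(\sigma_1)^5=I$. Lemma~\ref{lem:kernel} now shows that the
projectivization of $J$ factors through $\Gamma$.
\end{proof}

\subsection{Three reflections}

The next lemma is a simple case of the two-eigenvalue problem studied by
Freedman, Larsen and Wang \cite{FLW} for compact groups.

\begin{lem}\label{lem:dense}
Let $H$ be a subgroup of $J(\Br_6)$ generated by conjugates of
$J(\sigma_1)$. If $H$ acts irreducibly on $\C^5$, then its image in
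$\PGL_5(\C)$ is Zariski dense.
\end{lem}

\begin{proof}
Let $H^0$ be the identity component of the Zariski closure of $H$ in
$\GL_5(\C)$. The determinants of elements of $H$ are fifth roots of
unity, so $H^0\subset\SL_5(\C)$. Since five is prime, Clifford's theorem
leaves three possibilities. The group $H^0$ acts by scalars, or through
five distinct characters, or irreducibly.

In the first case $H^0$ is trivial and $H$ is finite. Then $H$ preserves
a definite Hermitian form. By Schur's lemma this form is proportional to
$g$, which is indefinite. This is a contradiction.

In the second case $H$ permutes five lines. A generator has order five,
so it fixes each line or permutes them cyclically. A matrix permuting
them cyclically has five distinct eigenvalues. Thus every generator
fixes each line, contrary to irreducibility.

In the third case $H^0$ is semisimple, and its Lie algebra is simple
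because five is prime. The irreducible five-dimensional representations
of simple Lie algebras show that $H^0$ is $\SL_5$, $\mathrm{SO}_5$, or
the image of the fourth symmetric power of $\SL_2$. The last two groups
preserve a nondegenerate quadratic form, unique up to scalar. A
generator of $H$ is then a similitude of this form, with some multiplier
$\kappa$. Its eigenvalues, counted with multiplicity, are invariant
under $\lambda\mapsto\kappa/\lambda$. The multiplicities of $1$ and
$\zeta$ differ, so $\kappa=1$ and $\kappa=\zeta^2$. This is impossible,
and $H^0=\SL_5$.
\end{proof}

\begin{prop}\label{prop:three}
There are three conjugates of $[R_1]$ in $\Gamma$ that generate a
subgroup $\Theta$ with $\rho(\Theta)$ Zariski dense.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the variety of idempotents of rank two in
$\End(\C^5)$. It is one $\PGL_5(\C)$-orbit, hence irreducible. The
triples that generate $\End(\C^5)$ as a unital algebra form a
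Zariski-open subset $\mathcal U\subset\mathcal E^3$.

To see that $\mathcal U$ is nonempty, write $\C^5=U_1\oplus U_2\oplus
U_3$ with summands of dimensions $2,2,1$. Let $E$ and $E'$ vanish on
$U_3$ and act on $U_j$, $j=1,2$, by
\[
 \begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
 \begin{pmatrix}j+1&j+1\\-j&-j\end{pmatrix}.
\]
Both belong to $\mathcal E$. The three summands are irreducible under
the pair. They are pairwise nonisomorphic, since $EE'$ has trace $j+1$
on $U_j$ for $j=1,2$. Hence the pair preserves exactly six nonzero
proper subspaces. For each of them, the elements of $\mathcal E$
preserving it form a proper closed subset. Choose $E''$ outside these
six subsets. The triple $(E,E',E'')$ acts irreducibly, so it lies in
$\mathcal U$ by Burnside's theorem.

By Proposition~\ref{prop:rho} and Lemma~\ref{lem:dense}, the group
$\rho(\Gamma)$ is Zariski dense. Therefore the $J(\Br_6)$-conjugates of
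$e_1/\delta$ are Zariski dense in $\mathcal E$, and some triple of them
lies in $\mathcal U$. The corresponding three conjugates of
$J(\sigma_1)$ act irreducibly. Apply Lemma~\ref{lem:dense} to the group
that they generate.
\end{proof}

\section{The hyperplane stabilizers}\label{sec:mirrors}

Fix $\Theta$ as in Proposition~\ref{prop:three}. Its generators are
complex reflections in vectors $w_1,w_2,w_3\in V_0$. Put
\[
 U=\{v\in V_0: h(v,w_1)=h(v,w_2)=h(v,w_3)=0\}.
\]
Then $\dim_KU\ge2$, and the three reflections fix $U$ pointwise.

\begin{lem}\label{lem:norms}
For every totally positive $d\in F$ there is $v\in U$ with $h(v,v)=d$.
\end{lem}

\begin{proof}
The form on $U$ is positive definite at $\zeta\mapsto\zeta^2$, so it is
nondegenerate. If $U\otimes_K\C$ contained a negative vector, then
$\Theta$ would fix a point of $\B^4$. Since $\Gamma$ is discrete,
$\Theta$ would be finite, contrary to the density of $\rho(\Theta)$.
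Thus $U$ is positive definite at both places.

The function $q(v)=h(v,v)$ is a totally positive definite quadratic form
on the $F$-vector space $U$, of dimension at least four. The form
$q(v)-dt^2$ has at least five variables and is indefinite at both real
places. By the Hasse--Minkowski theorem it has a nontrivial zero over
$F$. Since $q$ is anisotropic, this zero has $t\ne0$, and $q(v/t)=d$.
\end{proof}

\begin{prop}\label{prop:restriction}
Let $V$ be an admissible space of dimension four. Some finite-index
subgroup of $\Gamma(V)$ has a homomorphism to $\Gamma(V_1)$ with
Zariski-dense image.
\end{prop}

\begin{proof}
Compute determinants in any bases, and put $d=\det V_0/\det V$. Both
determinants are negative at the first real place and positive at the
second, so $d$ is totally positive. Choose $v\in U$ of norm $d$. The
complement $v^\perp\subset V_0$ is admissible, and its determinant
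equals that of $V$ in $F^\times/N_{K/F}(K^\times)$. By Landherr's
theorem \cite[Ch.~10]{Scharlau}, a Hermitian space over $K$ is
determined by its dimension, its determinant class and its signatures.
We may therefore identify $V$ with $v^\perp$.

Let $M\cong\B^3$ be the hyperplane of $\B^4$ orthogonal to $v$. The
restriction map
\[
 \pi\colon\Stab_{\PU(4,1)}(M)\longrightarrow\PU(3,1)
\]
is proper. Hence $S=\Stab_\Gamma(M)$ has discrete image under $\pi$, and
$S\cap\ker\pi$ is finite.

Let $L$ be an $\OO$-lattice in $V$, and extend its unitary group to
$V_0$ by fixing $v$. The extended group preserves $L\oplus\OO v$. Since
$\Gamma$ is commensurable with the projective unitary group of this
$\OO$-lattice, a finite-index subgroup of the extended group maps into
$S$. Thus the discrete group $\pi(S)$ contains a finite-index subgroup
of the lattice $\Gamma(V)$, and the two groups are commensurable.

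By Selberg's lemma, $S$ has a torsion-free subgroup $S'$ of finite
index, and we may assume that $\pi(S')\subset\Gamma(V)$. Then $\pi$
maps $S'$ isomorphically onto a finite-index subgroup of $\Gamma(V)$.
Since $v\in U$, the group $S$ contains $\Theta$, so $\rho(S)$ is Zariski
dense. The same holds for $\rho(S')$, because $\PGL_5(\C)$ is connected.
The required homomorphism is $\rho\circ(\pi|_{S'})^{-1}$.
\end{proof}

\subsection{Independent representations}

We first record a dimension count.

\begin{lem}\label{lem:noext}
A continuous homomorphism $\PU(3,1)\to\PGL_5(\C)$ does not have
Zariski-dense image.
\end{lem}

\begin{proof}
Otherwise the complex span of the image of the Lie algebra would be a
nonzero ideal of $\mathfrak{sl}_5(\C)$, of dimension at most $15$.
\end{proof}

We use the following case of Margulis' commensurator superrigidity
theorem \cite[Theorem~VII.5.4]{Margulis91}. Let $\Lambda\subset\PU(3,1)$
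be a lattice, and let $C\supset\Lambda$ be a subgroup of its
commensurator that is dense in $\PU(3,1)$. If a homomorphism
$C\to\PGL_5(\C)$ maps $\Lambda$ onto an unbounded Zariski-dense
subgroup, then it extends continuously to $\PU(3,1)$.

\begin{prop}\label{prop:many}
Let $V$ be an admissible space of dimension four, and let $k\ge1$. Some
finite-index subgroup of $\Gamma(V)$ has a homomorphism to
$\Gamma(V_1)^k$ whose image is Zariski dense in $\PU(4,1)^k$.
\end{prop}

\begin{proof}
Consider homomorphisms to $\Gamma(V_1)$ with Zariski-dense image,
defined on lattices commensurable with $\Gamma(V)$. Call two of them
equivalent if, on a common finite-index subgroup, they differ by an
algebraic automorphism of $\PGL_5(\C)$. The commensurator $C$ of
$\Gamma(V)$ acts on the equivalence classes by conjugation in the
source. It contains the projective unitary group of $V$, so it is dense
in $\PU(3,1)$.

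Let $\psi\colon\Lambda\to\Gamma(V_1)$ be given by
Proposition~\ref{prop:restriction}. Suppose that the orbit of its class
is finite. The stabilizer $C_0$ of this class contains $\Lambda$ and has
finite index in $C$. For $x\in C_0$ there is an automorphism $\alpha(x)$
such that
\[
 \psi(x\gamma x^{-1})=\alpha(x)\bigl(\psi(\gamma)\bigr)
\]
for all $\gamma$ in a finite-index subgroup of $\Lambda$. Zariski
density makes $\alpha(x)$ unique, so $\alpha$ is a homomorphism. For
$x\in\Lambda$, the automorphism $\alpha(x)$ is conjugation by $\psi(x)$.

The elements $x$ for which $\alpha(x)$ is inner form a subgroup $C_1$ of
index at most two in $C_0$. We obtain a homomorphism
$C_1\to\PGL_5(\C)$ extending $\psi$. The group $C_1$ is dense, since it
has finite index in a dense subgroup of a connected group. The group
$\psi(\Lambda)$ is infinite and discrete, hence unbounded. Margulis'
theorem extends $\psi$ to $\PU(3,1)$, contradicting
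Lemma~\ref{lem:noext}.

Thus there are pairwise inequivalent homomorphisms
$\psi_1,\ldots,\psi_k$, which we restrict to a common finite-index
subgroup of $\Gamma(V)$. Let $Z\subset\PGL_5(\C)^k$ be the Zariski
closure of the image of $(\psi_1,\ldots,\psi_k)$. It surjects onto each
factor. By Goursat's lemma, its projection to two factors is either
their product or the graph of an automorphism, and inequivalence
excludes the graph. A subgroup of a finite product of perfect groups
that surjects onto every pair of factors is the whole product, as one
sees by taking iterated commutators. Hence $Z=\PGL_5(\C)^k$.
\end{proof}

\section{Comparison of the commensurability classes}\label{sec:comparison}

It is standard that the commensurability class of $\Gamma(V)$ determines
the form on $V$ up to similarity and field automorphism. We include the
argument in the case needed.

\begin{prop}\label{prop:classes}
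Let $p$ and $q$ be distinct primes congruent to $\pm2$ modulo five.
No conjugate of $\Gamma(V_p)$ is commensurable with $\Gamma(V_q)$.
\end{prop}

\begin{proof}
Put $\Lambda_p=\SU(V_p)\cap\GL_4(\OO)$, and define $\Lambda_q$ in the
same way. The determinant of an integral unitary matrix is a root of
unity in $K$, so the projective images of these groups have finite index
in $\Gamma(V_p)$ and $\Gamma(V_q)$.

Suppose that the assertion fails. Then there are a complex linear
isometry $T\colon V_p\otimes_K\C\to V_q\otimes_K\C$ and a finite-index
subgroup $\Lambda\subset\Lambda_p$ with
\[
 T\Lambda T^{-1}\subset\{\pm1,\pm i\}\cdot\Lambda_q .
\]
After shrinking $\Lambda$, we may assume that
$T\Lambda T^{-1}\subset\Lambda_q$. By Borel density, $\Lambda$ acts
irreducibly on $V_p\otimes_K\C$, so its $K$-span is $\End_K(V_p)$.
Conjugation by $T$ is therefore a $K$-algebra isomorphism
$\End_K(V_p)\to\End_K(V_q)$. By the Skolem--Noether theorem, a scalar
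multiple of $T$ is a $K$-linear map $V_p\to V_q$. This map is a
similitude, with some multiplier $\mu\in F^\times$.

Since $\mu^4=N_{K/F}(\mu^2)$, comparison of determinants shows that
$p/q$ is a norm from $K$. The prime $p$ generates $(\Z/5\Z)^\times$, so
it is inert in $K$. Every norm from $K$ to $F$ therefore has even
valuation at $p$, whereas $p/q$ has valuation one.
\end{proof}

Complex conjugation of coordinates normalizes each $\Lambda_p$, so the
conclusion also holds for conjugation by antiholomorphic isometries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:many} gives a homomorphism
$\Lambda\to\Gamma(V_1)^k$ with Zariski-dense image, and
$\Gamma(V_1)^k$ is discrete. The first component of this homomorphism
has infinite discrete image in $\PU(4,1)$, so it is unbounded as well as
Zariski dense. By Lemma~\ref{lem:noext} it does not extend to
$\PU(3,1)$. Hence $\Lambda$ is not superrigid.
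Proposition~\ref{prop:classes} separates the classes of the
$\Gamma(V_p)$, and there are infinitely many primes
$p\equiv\pm2\pmod5$.
\end{proof}

\begin{rmk}
The lattices in Theorem~\ref{thm:main} are arithmetic, so the theorem
does not answer \cite[Question~3.5]{FisherICM}. It also leaves open
whether superrigidity fails for infinitely many classes in $\PU(n,1)$
when $n=2$ or $n\ge4$. Restriction to two-balls in $\B^4$ gives only one
class, because all admissible spaces of a given odd dimension over $K$
are similar.
\end{rmk}

\section{Retractions and cusps}\label{sec:retract}

\begin{prop}\label{prop:cusp}
Let $\Delta\subset\PU(n,1)$ be a lattice, and let $M\cong\B^m$,
$1\le m<n$, be a complex totally geodesic subspace of $\B^n$. Suppose
that the image of the restriction map
\[
 \pi\colon\Stab_\Delta(M)\longrightarrow\PU(m,1)
\]
is a lattice that is not cocompact. Then $\pi$ does not extend to a
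homomorphism $\Delta\to\PU(m,1)$.
\end{prop}

\begin{proof}
Choose a cusp point $\xi\in\partial M$ of the image of $\pi$. It is
fixed by a parabolic element of $\Delta$, so it is a cusp point of
$\Delta$. Let $N=\C^{n-1}\times\R$ be the Heisenberg group at $\xi$,
with center $\R$. The group $\Delta\cap N$ is a lattice in $N$ and has
finite index in the stabilizer of $\xi$ in $\Delta$ \cite{GR}.

In suitable coordinates, the stabilizer of $M$ in $N$ is
$N_0=\C^{m-1}\times\R$. Restriction identifies it with the Heisenberg
group of $\PU(m,1)$ at $\xi$. The group $\Delta\cap N_0$ has finite
index in the stabilizer of $\xi$ in $\Stab_\Delta(M)$, which acts
cocompactly on a horosphere of $M$. Thus $\Delta\cap N_0$ is a lattice
in $N_0$.

The centralizer of $N_0$ in $N$ is $N_1=(\C^{m-1})^\perp\times\R$. The
subgroup $N_0$ is rational for the rational structure on $N$ defined by
$\Delta\cap N$, and hence so is $N_1$. Therefore $\Delta\cap N_1$ is a
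lattice in $N_1$. Since $m<n$, this lattice is not abelian. Choose
$a,b\in\Delta\cap N_1$ with
\[
 z=aba^{-1}b^{-1}\ne1 .
\]
The element $z$ lies in the center of $N$, so $z\in\Delta\cap N_0$ and
$\pi(z)\ne1$.

Suppose that $\varphi\colon\Delta\to\PU(m,1)$ extends $\pi$. Then
$\varphi(a)$ and $\varphi(b)$ centralize a lattice in $N_0$, and by
Zariski density they centralize $N_0$. An element of $\PU(m,1)$ with
this property fixes $\xi$. Its dilation is trivial because it commutes
with the center of $N_0$, and its rotation is trivial because it acts
trivially on $N_0/\R$. So it lies in the center of $N_0$. Consequently
$\varphi(a)$ and $\varphi(b)$ commute, and $\pi(z)=\varphi(z)=1$. This
is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
The variety $X$ is defined by a Hermitian space $V$ of signature $(n,1)$
over an imaginary quadratic field $E$. Every positive vector of $V$
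defines a totally geodesic divisor of finite volume.

Let $\Delta\backslash\B^n$ be a finite cover of $X$, and let $D$ be a
totally geodesic divisor of finite volume in it. Lift $D$ to a
hyperplane $M$, orthogonal to a vector $v\in V\otimes_E\C$. Consider the
elements of $\SU(V)$ that preserve $M$ and whose projective classes lie
in $\Delta$. Their commutators fix $v$, and by Borel density they
generate a group acting irreducibly on $v^\perp$. The fixed space of
this group is thus the line $\C v$, which is therefore defined over $E$.

It follows that $v^\perp$ is an indefinite Hermitian space of dimension
$n\ge3$ over $E$. Its underlying rational quadratic form is indefinite
in at least six variables, so it is isotropic. Hence $D$ is not compact.
A retraction onto $D$ would induce, on orbifold fundamental groups, an
extension of $\Stab_\Delta(M)\to\PU(n-1,1)$ to $\Delta$.
Proposition~\ref{prop:cusp} excludes this.
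\end{proof}

\begin{rmk}
The obstruction comes entirely from the cusp. Stover's question for
compact geodesic suborbifolds is not settled by this argument.
\end{rmk}

\end{document}
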